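# Coupling Hypoelliptic Diffusions within Bounded Distance: the H.-Q. Li inequality in every step

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two Brownian motions on an arbitrary Carnot group can be coupled so that, at a prescribed time, their distance is almost surely at most a constant multiple of their initial distance. Equivalently, the H.-Q. Li inequality $|\nabla P_tf|\le K\,P_t|\nabla f|$ holds in every step. The result extends to all connected Lie groups of polynomial growth and to all bracket-generating systems on compact manifolds. It rests on bounds of optimal order for logarithmic derivatives of the heat kernel, and it yields logarithmic Sobolev and Li–Yau inequalities. Earlier work treated special groups of step two (Li (2006), Bakry, Baudoin, Bonnefont and Chafaï (2008), Eldredge (2010), Hu and Li (2010), Zhang (2023)). The method loosely resembles the rescaled cycles of Banerjee and Kendall (2018).

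## 1 Introduction

Two probability measures on a metric space are *coupled within distance $r$* if they are the laws of random points $Z,\widetilde Z$, defined on one probability space, with $d(Z,\widetilde Z)\le r$ almost surely. We ask when the time-$t$ laws of a diffusion, started from two different points, can be coupled within a fixed multiple of the distance between those points.

Let $M$ be a connected smooth manifold without boundary, carrying a smooth positive measure $m$. Let $V_1,\dots,V_k$ be smooth vector fields satisfying Hörmander's bracket condition, and put
$$\nabla f=(V_1f,\dots,V_kf),\qquad L=-\sum_{i=1}^kV_i^*V_i .$$
We assume that the Carnot–Carathéodory distance $d$ is complete. Balls and Lipschitz functions always refer to $d$. Write $P_t=e^{tL}$, and let $p_t(x,y)$ be the smooth symmetric kernel of $P_t$. On a Lie group we take left-invariant fields and a right Haar measure, so that $L=\sum V_i^2$. For example, Euclidean Brownian motion together with its iterated Stratonovich integrals up to order $n$ is, up to a linear time change, the $L$-diffusion on a free Carnot group of step $n$.

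The *H.-Q. Li inequality* holds at time $t$, with constant $K$, if
$$|\nabla P_tf|\;\le\;K\,P_t|\nabla f|\qquad\text{for all bounded Lipschitz } f. \tag{1}$$
By Kuwada's duality [20], this is the analytic form of our question: it corresponds to coupling $P_t(x,\cdot)$ and $P_t(\widetilde x,\cdot)$ within distance $K\,d(x,\widetilde x)$.

For Brownian motion on a Riemannian manifold, (1) holds for all $t$ with $K=1$ exactly when the Ricci curvature is non-negative [25]. The coupling then comes from parallel transport. Hypoelliptic diffusions have no such curvature bound, and even on the Heisenberg group immersion couplings cannot keep the distance bounded [4].

Driver and Melcher [8] proved the weaker inequalities $|\nabla P_tf|^q\le K_qP_t|\nabla f|^q$, for $q>1$, on the Heisenberg group. Melcher [22] extended them to all Lie groups, with $K_q$ independent of $t$ in the nilpotent case. The endpoint $q=1$ is the one that gives logarithmic Sobolev and isoperimetric inequalities. Li [21] reached it on the Heisenberg group, and two further proofs appear in [1]. It was then obtained for H-type groups [10, 16] and for certain other groups of step two [31]. These proofs depend on explicit integral formulae for the heat kernel.

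In a general setting, Coulhon, Jiang, Koskela and Sikora [5] obtained $|\nabla P_tf|^2\le CP_{ct}|\nabla f|^2$, where both the exponent and the time differ from (1). Related transport inequalities on Carnot groups are studied in [11]. To our knowledge, (1) has remained open for general groups of step two, and has not been proved for any Carnot group of step three or more.

The missing ingredient has been control of $\nabla\log p_t$. Gaussian bounds on $p_t$ and $\nabla p_t$ have unmatched constants in their exponents, so dividing one by the other loses an exponential factor. Bounds of optimal order are known on compact Riemannian manifolds [15], and on sub-Riemannian manifolds away from abnormal minimizers [24].

In this article we obtain such bounds by an argument that loosely resembles one of Banerjee and Kendall [2]. Their coupling construction for polynomial Stratonovich integrals is divided into *cycles*. Each cycle is rescaled to unit size, so that a single estimate serves for all of them. Within a cycle, the perturbation is made smaller as the process gets further from the origin, so that its effect stays of order one. We work with the diffusion bridge from $x$ to $y$. We cut the bridge into $N$ cycles and tune $N$ so that lengthening one cycle changes $p_t(x,y)$ by a bounded factor. The right $N$ turns out to be of order $1+d(x,y)^2/t$. No theorem of [2] is used.

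We work under the following assumption, where $T_0$ is either $1$ or $\infty$.

**(H)** There are constants $c_0,C_0>0$ such that the following hold for all $x,y\in M$ and $0<t<T_0$, with $B=B(x,\sqrt t)$, $2B=B(x,2\sqrt t)$ and $\rho=d(x,y)^2/t$.

- **(H1)** $m(2B)\le C_0\,m(B)$.
- **(H2)** $\int_B|f-f_B|\,dm\le C_0\sqrt t\int_{2B}|\nabla f|\,dm$ for Lipschitz $f$, where $f_B$ is the mean of $f$ on $B$.
- **(H3)** $p_t(x,y)\ge c_0\,m(B)^{-1}e^{-C_0\rho}$, and $t^j|\partial_t^jp_t(x,y)|\le C_0\,m(B)^{-1}e^{-c_0\rho}$ for $j=0,1,2$.
- **(H4)** $\sqrt t\,|\nabla_xp_t(x,y)|\le C_0\,m(B)^{-1}e^{-c_0\rho}$.

**Lemma 1.** *Assumption (H) holds with $T_0=\infty$ on*

*(a) every connected Lie group of polynomial growth, in particular every Carnot group;*

*(b) every compact manifold;*

*(c) every Riemannian normal covering of a compact manifold whose deck group has polynomial growth, with $L$ the Laplace–Beltrami operator.*

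*It holds with $T_0=1$ on every connected Lie group.*

*Proof.* These are published results. Conditions (H1) and (H2) imply (H3) [13, 27, 29, 7]. For (a), see [26] and [30, Chapters IV and VIII].

For (b), (H1) is in [23] and (H2) is in [18, 13]. The kernel bounds for $t\le1$ are in [19]. For $t\ge1$ the kernel is bounded above and below, and its derivatives decay exponentially because of the spectral gap.

For (c), see [6] and [9]. The last assertion follows from left-invariance and the local estimates of [30, Chapter V] and [18]. ∎

**Remark 2.** Condition (H4) cannot be dropped. On non-compact spaces satisfying (H1)–(H3) with $T_0=\infty$, it is a consequence of (1) with $K$ independent of $t$ [5].

**Theorem 3.** *In cases (a), (b) and (c) of Lemma 1 there is a constant $K$ such that (1) holds for all $t>0$. For all $t,x,\widetilde x$, the laws $P_t(x,\cdot)$ and $P_t(\widetilde x,\cdot)$ can be coupled within distance $K\,d(x,\widetilde x)$. On an arbitrary connected Lie group the same assertions hold with $Ke^{Kt}$ in place of $K$.*

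Theorem 3 follows from Lemma 1 and Theorem 12, which is proved in Section 4. The main new estimates are Lemma 7 and Theorem 9.

## 2 Technical preliminaries

From now on (H) is assumed. Constants $c,C,C_1,\dots$ are positive and depend only on $c_0,C_0$. The unnumbered ones may vary between occurrences.

Call $t>0$ *admissible* if $t<T_0/C_*$, where $C_*$ is a constant that we enlarge finitely many times. When $T_0=\infty$, every $t>0$ is admissible. Each argument at time $t$ uses (H) only at times bounded by a constant multiple of $t$.

Closed balls are compact, since $d$ is complete. By (H1), volume grows at most exponentially, so $P_t1=1$ [29]. A Lipschitz function $f$ has weak derivatives $V_if$, with $|\nabla f|\le\operatorname{Lip}(f)$ almost everywhere [13].

The first lemma absorbs the mismatch of Gaussian constants into an increase of time.

**Lemma 4.** *There is a constant $a\ge1$ such that, for admissible $s$ and all $x,y$,*
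$$s^j\,|\partial_\sigma^jp_\sigma(x,y)|\le C\,p_{(1+a)s}(x,y)\qquad(j=0,1,2;\ \ s/2\le\sigma\le3s/2), \tag{2}$$
$$\sqrt s\,|\nabla_xp_s(x,y)|\le C\,p_{(1+a)s}(x,y). \tag{3}$$

*Proof.* By (H1), (H3) and (H4), the left-hand sides are at most
$$C\,m(B(x,\sqrt s))^{-1}\exp\bigl(-c_0d(x,y)^2/(2s)\bigr).$$
Choose $a\ge 1$ with $C_0/(1+a)\le c_0/2$. Apply the lower bound of (H3) at time $(1+a)s$, and compare the volumes by (H1). ∎

The second lemma is a form of Glaeser's inequality [12].

**Lemma 5.** *Let $q$ be positive and $C^2$ on $[s/2,3s/2]$. Suppose that $q(s)\le Q$, and that $s^2|q''|\le Q$ on this interval. Then $s^2q'(s)^2\le6\,q(s)\,Q$.*

*Proof.* For $0<h\le s/2$, Taylor's formula gives
$$0<q(s\pm h)\le q(s)\pm hq'(s)+\frac{Qh^2}{2s^2}.$$
Hence $|q'(s)|\le q(s)/h+Qh/(2s^2)$. Taking $h=\frac s2\sqrt{q(s)/Q}$ gives $s|q'(s)|\le\frac94\sqrt{q(s)Q}$. ∎

## 3 Logarithmic derivatives of the heat kernel

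We first estimate the contribution of one cycle. We then concatenate cycles and choose their number.

### 3.1 Case of a single cycle

**Lemma 6.** *For admissible $s$ and all $x,y$,*
$$\bigl(s\,\partial_s\log p_s(x,y)\bigr)^2+s^2\bigl|\partial_s^2\log p_s(x,y)\bigr|\;\le\;C\,\frac{p_{(1+a)s}(x,y)}{p_s(x,y)} .$$

*Proof.* By (2), Lemma 5 applies to $q(\sigma)=p_\sigma(x,y)$ with $Q=Cp_{(1+a)s}(x,y)$. So $(sq'/q)^2\le6Q/q$ at $\sigma=s$. Since $(\log q)''=q''/q-(q'/q)^2$, we also get $s^2|(\log q)''|\le7Q/q$. ∎

The ratio on the right can be exponentially large. However, it appears only to the first power, so its mean under a bridge can be computed exactly.

### 3.2 Case of many cycles

**Lemma 7.** *For admissible $t$, all $x,y$, and every integer $N\ge1$,*
$$t^2\,\partial_t^2\log p_t(x,y)\;\ge\;-\,C\,N\,\frac{p_{t+at/N}(x,y)}{p_t(x,y)} . \tag{4}$$
*The constant $C$ does not depend on $N$.*

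*Proof.* Put $x_0=x$, $x_N=y$ and $q_i(t)=p_{t/N}(x_{i-1},x_i)$. By the Chapman–Kolmogorov identity,
$$u(t):=p_t(x,y)=\int_{M^{N-1}}\prod_{i=1}^Nq_i(t)\;dm(x_1)\cdots dm(x_{N-1}).$$
Write $s=t/N$. By (2), at times in $[t/2,3t/2]$ the integrand and its first two time derivatives are bounded by a multiple of $\prod_ip_{(1+a)s}(x_{i-1},x_i)$. This product has integral $p_{(1+a)t}(x,y)<\infty$. We may therefore differentiate twice under the integral sign.

Let $\mathbb E$ denote expectation for the probability density $u(t)^{-1}\prod_iq_i(t)$. This is the law of the bridge from $x$ to $y$, observed at the ends of the cycles. Put $S=\sum_i(\log q_i)'(t)$. The derivative $t\,\partial_t$ acts on $q_i$ as $s\,\partial_s$, so Lemma 6 gives
$$t^2\bigl((\log q_i)'\bigr)^2+t^2\bigl|(\log q_i)''\bigr|\;\le\;C\,\frac{p_{(1+a)s}(x_{i-1},x_i)}{p_s(x_{i-1},x_i)} . \tag{5}$$
Multiplying the bridge density by the last ratio replaces the duration $s$ of the $i$th cycle by $(1+a)s$. Hence, for each $i$,
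$$\mathbb E\left[\frac{p_{(1+a)s}(x_{i-1},x_i)}{p_s(x_{i-1},x_i)}\right]=\frac{p_{t+as}(x,y)}{p_t(x,y)} . \tag{6}$$
In particular $S^2$ and each $(\log q_i)''$ are integrable. Differentiation gives
$$\frac{u'}u=\mathbb E[S],\qquad\frac{u''}u=\mathbb E[S^2]+\sum_{i=1}^N\mathbb E[(\log q_i)''].$$
Consequently
$$(\log u)''=\operatorname{Var}(S)+\sum_{i=1}^N\mathbb E[(\log q_i)''].$$
Discard the variance and apply (5) and (6). ∎

**Remark 8.** The gain in (4) is the factor $N$ in place of $N^2$. All interaction between different cycles sits in the variance, which has a favourable sign. There is an elementary analogue for Markov chains with jump rates at most $\lambda$. There $e^{\lambda t}p_t(x,y)$ is a power series in $t$ with non-negative coefficients, so its logarithm is convex in $\log t$.

**Theorem 9.** *For admissible $t$ and all $x,y$,*
$$c\,\frac{d(x,y)^2}t-C\;\le\;t\,\partial_t\log p_t(x,y)\;\le\;C\Bigl(1+\frac{d(x,y)^2}t\Bigr), \tag{7}$$
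$$|\nabla_x\log p_t(x,y)|+|\nabla_y\log p_t(x,y)|\;\le\;C\Bigl(\frac1{\sqrt t}+\frac{d(x,y)}t\Bigr). \tag{8}$$

*Proof.* Fix $x,y,t$, and put
$$\psi(\tau)=\log p_{\tau t}(x,y),\qquad D=1+d(x,y)^2/t .$$
Then (7) is a statement about $\psi'(1)$. The plan is to show that $\psi'$ cannot decrease quickly. It must then be comparable with the increments of $\psi$ over intervals of fixed length, and those are given by the Gaussian bounds.

**A: Choosing the number of cycles**

There is a constant $C_1$ such that, for $0<\tau\le3$ and $R\ge1$,
$$\psi'\le R\ \text{ on }[\tau,\tau+3a/R]\quad\Longrightarrow\quad\psi''(\tau)\ge-C_1R/\tau^2 . \tag{9}$$
Indeed, apply (4) at time $\tau t$ with $N=\lceil R\rceil\le2R$. Since $a\tau/N\le3a/R$, the ratio in (4) equals
$$\exp\bigl(\psi(\tau+a\tau/N)-\psi(\tau)\bigr)\le e^{3a}.$$

**B: Deducing the estimates**

**Phase 1: the upper bound in (7).** Let $Q$ be the maximum of $(3-\tau)\psi'(\tau)$ over $[1,3]$. Since $2\psi'(1)\le Q$, it suffices to prove $Q\le CD$. We may assume $Q\ge6a$.

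Let $\tau_*$ be a maximizer, and put $\ell=3-\tau_*\in(0,2]$ and $R=2Q/\ell\ge1$. Then $\psi'(\tau_*)=R/2$. By maximality, $\psi'\le R$ on $[\tau_*,\tau_*+\ell/2]$. As $3a/R\le\ell/4$, implication (9) gives
$$\psi''\ge-C_1R\qquad\text{on }[\tau_*,\tau_*+\ell/4].$$
Put $c_1=\min\{1/4,\,1/(8C_1)\}$. On $[\tau_*,\tau_*+c_1\ell]$ we then have
$$\psi'\ge R/2-2C_1c_1R\ge R/4 .$$
So $\psi$ increases across this interval by at least $c_1\ell R/4=c_1Q/2$. By (H1) and (H3), the oscillation of $\psi$ on $[1,3]$ is at most $CD$. Thus $Q\le CD$.

**Phase 2: semiconvexity.** Apply the bound just proved at the times $\tau t$. It gives
$$\psi'\le CD\qquad\text{on }[1/2,\,1+3a], \tag{10}$$
where we may take $C\ge1$. Using (9) with $R=CD$, we obtain
$$\psi''\ge-C_2D\qquad\text{on }[1/2,1]. \tag{11}$$

**Phase 3: the lower bound in (7).** Fix $\kappa\in(0,1/2]$ with $c_0/\kappa\ge C_0+1$. Compare the lower bound of (H3) at time $t$ with the upper bound at time $\kappa t$. Together with (H1), this gives
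$$\psi(1)-\psi(\kappa)\ge D-C_3 . \tag{12}$$
Define the constants
$$\gamma=\frac{2C_1}{\kappa^2},\qquad\varepsilon=\frac{e^{-\gamma}}{4(1+C_2)},\qquad D_0=\max\Bigl\{2C_3,\frac{3a}{\varepsilon^2}\Bigr\}.$$
If $D\le D_0$, then $|\psi'(1)|\le C$ directly from (H3). It therefore suffices to show that $\psi'(1)>\varepsilon D$ whenever $D>D_0$.

Suppose instead that $D>D_0$ and $\psi'(1)\le\varepsilon D$. By (11), $\psi'\le(1+C_2)\varepsilon D$ on $[1-\varepsilon,1]$. We claim that
$$\psi'(\tau)<b(\tau):=2(1+C_2)\,\varepsilon D\,e^{\gamma(1-\tau)}\qquad\text{for all }\tau\in[\kappa,1].$$
If not, let $\tau_1$ be the largest point of $[\kappa,1]$ at which $\psi'=b$. Then $\tau_1<1-\varepsilon$. Put $R=b(\tau_1)$, so that $R\ge\varepsilon D\ge3a/\varepsilon\ge1$. We have $\psi'\le b\le R$ on $[\tau_1,1]$, and this interval contains $[\tau_1,\tau_1+3a/R]$. Hence (9) yields
$$\psi''(\tau_1)\ge-C_1R/\kappa^2=-\gamma R/2 .$$
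On the other hand, $\psi'-b$ vanishes at $\tau_1$ and is negative to its right. So $\psi''(\tau_1)\le b'(\tau_1)=-\gamma R$. This contradiction proves the claim.

Since $b\le D/2$ on $[\kappa,1]$, the claim gives $\psi(1)-\psi(\kappa)\le D/2$. By (12), $D\le2C_3$, contrary to $D>D_0$.

**Phase 4: the spatial gradient.** Separate a first cycle of length $s=t/(2D)$. By (3) and the Chapman–Kolmogorov identity,
$$|\nabla_xp_t(x,y)|\le\int|\nabla_xp_s(x,z)|\,p_{t-s}(z,y)\,dm(z)\le\frac C{\sqrt s}\,p_{t+as}(x,y).$$
Differentiation under the integral is permitted, because (H4) bounds $\nabla_xp_s(x,z)$ uniformly in $z$ and locally uniformly in $x$. By (10),
$$\frac{p_{t+as}(x,y)}{p_t(x,y)}=\exp\Bigl(\psi\bigl(1+\tfrac a{2D}\bigr)-\psi(1)\Bigr)\le C .$$
Thus $|\nabla_x\log p_t|\le C\sqrt{D/t}$. The bound in $y$ follows from the symmetry of the kernel. ∎

**Remark 10.** The Euclidean heat kernel shows that the orders in (7) and (8) are optimal. The proof of (7) used only (H1) and (H3). No assumption was made about cut loci or abnormal minimizers.

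## 4 Coupling within bounded distance

We now deduce (1) from a weighted inequality of Cheeger type. This route follows one of the proofs for the Heisenberg group in [1]. The integration by parts is in the spirit of the $U$-bounds of [14, 17]. Here the vector field is built from the heat kernel itself, so we need no information about the Laplacian of the distance.

**Lemma 11.** *Fix $o\in M$ and an admissible $t$. Put $p=p_t(o,\cdot)$ and $w=t^{-1/2}+d(o,\cdot)/t$. For every bounded Lipschitz $f$ there is a number $\bar f$ such that*
$$\int|f-\bar f|\,w\,p\,dm\;\le\;C\int|\nabla f|\,p\,dm . \tag{13}$$

*Proof.* Since $Lp=\partial_tp_t(o,\cdot)$, Theorem 9 gives
$$Lp\ge\Bigl(cw^2-\frac Ct\Bigr)p,\qquad|\nabla p|\le Cwp .$$
Also $|\nabla w|\le1/t$. Let $g\ge0$ be Lipschitz with compact support. Integrating by parts,
$$\int g\Bigl(cw-\frac C{tw}\Bigr)p\,dm\le\int\frac gw\,Lp\,dm=-\int\nabla\Bigl(\frac gw\Bigr)\cdot\nabla p\,dm\le C\int\Bigl(|\nabla g|+\frac g{tw}\Bigr)p\,dm .$$
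Therefore
$$\int g\,w\,p\,dm\le C_4\int|\nabla g|\,p\,dm+C_4\int\frac g{tw}\,p\,dm .$$
Put $J=\sqrt{2C_4}$ and $B=B(o,J\sqrt t)$. Outside $B$ we have $tw^2\ge J^2$, so $C_4/(tw)\le w/2$. That part of the last integral can be absorbed on the left. Inside $B$ we use $1/(tw)\le t^{-1/2}$. We obtain
$$\int g\,w\,p\,dm\le C\int|\nabla g|\,p\,dm+\frac C{\sqrt t}\int_Bg\,p\,dm . \tag{14}$$
This extends to every bounded Lipschitz $g\ge0$: apply it to $g\,(1-d(o,\cdot)/r)_+$ and let $r\to\infty$.

Take $\bar f=f_B$ and $g=|f-\bar f|$, so that $|\nabla g|\le|\nabla f|$ almost everywhere. By (H3), $p$ lies between two constant multiples of $m(B(o,\sqrt t))^{-1}$ on $2B$. Hence (H2) gives
$$\frac1{\sqrt t}\int_Bg\,p\,dm\le C\int_{2B}|\nabla f|\,p\,dm .$$
Substituting in (14) proves (13). ∎

**Theorem 12.** *Assume (H). There is a constant $K$, depending only on $c_0$ and $C_0$, with the following properties. Put $K_t=K$ if $T_0=\infty$, and $K_t=Ke^{Kt}$ if $T_0=1$. Then, for every $t>0$:*

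*(i) $|\nabla P_tf|\le K_t\,P_t|\nabla f|$ for all bounded Lipschitz $f$;*

*(ii) for all $x,\widetilde x$ there is a coupling of $L$-diffusions $X,\widetilde X$, started from $x,\widetilde x$, such that $d(X(t),\widetilde X(t))\le K_t\,d(x,\widetilde x)$ almost surely.*

*Proof.*

**A: The gradient inequality**

Let $t$ be admissible and fix $o\in M$. By (H4) and the volume growth bound, $P_tf$ may be differentiated under the integral sign. Since $P_t1=1$,
$$\nabla P_tf(o)=\int\bigl(f(y)-\bar f\bigr)\,\nabla_xp_t(x,y)\big|_{x=o}\,dm(y).$$
By (8) and then (13),
$$|\nabla P_tf(o)|\le C\int|f-\bar f|\,w\,p\,dm\le C_5\,P_t|\nabla f|(o).$$
This proves (i) when $T_0=\infty$.

When $T_0=1$, divide $t$ into $n\le C(1+t)$ equal admissible parts. The inequality just proved shows that $P_{t/n}$ preserves bounded Lipschitz functions. Iterating it gives (i) with constant $C_5^{\,n}\le Ke^{Kt}$, for a suitable $K$.

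**B: The coupling**

This is an instance of Kuwada's duality [20], and we include a short proof. Let $\ell=d(x,\widetilde x)$, and let $\eta:[0,\ell]\to M$ be a unit-speed horizontal minimizer from $x$ to $\widetilde x$. Fix a non-empty closed set $A$, and write $A^r=\{z:d(z,A)\le r\}$.

Let $\varphi$ be smooth and non-increasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[\delta,\infty)$, where $\delta>0$. Define
$$f_s=\varphi\bigl(d(\cdot,A)-K_ts\bigr),\qquad F(s)=P_tf_s(\eta(s)).$$
Then $\partial_sf_s\ge K_t|\nabla f_s|$ almost everywhere. By (H4) and dominated convergence, $\partial_sP_tf_s$ and $\nabla P_tf_s$ are jointly continuous in $s$ and the space variable. So $F$ is absolutely continuous, and (i) gives
$$F'(s)\ge P_t(\partial_sf_s)(\eta(s))-|\nabla P_tf_s|(\eta(s))\ge0\qquad\text{for almost every }s.$$
Hence
$$P_t(x,A)\le F(0)\le F(\ell)\le P_t\bigl(\widetilde x,A^{K_t\ell+\delta}\bigr).$$
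Letting $\delta\downarrow0$ gives $P_t(x,A)\le P_t(\widetilde x,A^{K_t\ell})$ for every closed $A$.

By Strassen's theorem [28], this condition implies that the two laws can be coupled within distance $K_t\ell$. Sample $(X(t),\widetilde X(t))$ from such a coupling, and then sample each path from its conditional law given its position at time $t$. ∎

**Corollary 13.** *Assume (H) with $T_0=\infty$, as holds on every Carnot group. Then, for all $t>0$:*

*(i) for smooth compactly supported $f$,*
$$P_t(f^2\log f^2)-P_t(f^2)\log P_t(f^2)\le4K^2\,t\,P_t|\nabla f|^2;$$

*(ii) for $u=P_tf$, with $f\ge0$ bounded and not almost everywhere zero,*
$$|\nabla\log u|^2\le C\,\partial_t\log u+C/t .$$

*Proof.* (i) We use the standard interpolation argument, as in [1]. Put $g=f^2+\delta$ with $\delta>0$, and $u_s=P_{t-s}g$. Then $u_s\ge\delta$, and $u_s$, $\nabla u_s$, $Lu_s$ are bounded. Itô's formula gives
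$$P_t(g\log g)-P_tg\,\log P_tg=\int_0^tP_s\Bigl(\frac{|\nabla u_s|^2}{u_s}\Bigr)ds .$$
By Theorem 12(i) and the Cauchy–Schwarz inequality,
$$\frac{|\nabla u_s|^2}{u_s}\le K^2P_{t-s}\Bigl(\frac{|\nabla g|^2}g\Bigr)\le4K^2P_{t-s}|\nabla f|^2 .$$
Integrate in $s$ and let $\delta\downarrow0$.

(ii) Combining (8) with the lower bound in (7) gives
$$\frac{|\nabla_xp_t|^2}{p_t}\le C\,\partial_tp_t+\frac Ct\,p_t .$$
Multiply by $f(y)$ and integrate in $y$. By the Cauchy–Schwarz inequality, the left-hand side is then at least $|\nabla u|^2/u$. Divide by $u$. ∎

## 5 Conclusion

The H.-Q. Li inequality, and with it coupling within bounded distance, holds on Carnot groups of every step. More generally, it follows from volume doubling, the $L^1$ Poincaré inequality and a Gaussian bound on the gradient of the heat kernel. The heat kernel measures of all these spaces satisfy a logarithmic Sobolev inequality. Corollary 13(ii) also gives a Li–Yau inequality in arbitrary step, without a generalized curvature-dimension condition such as that of [3].

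Three questions are left open. Our constant $K$ depends on the constants in (H), and hence on the dimension, and it would be useful to know for which families of groups it stays bounded. Our coupling is built for one prescribed time, and gives no control of the distance at other times. Finally, we have treated only symmetric generators. Lemma 7 uses nothing beyond the Chapman–Kolmogorov identity and the comparison (2), so it may also be useful when a drift is needed to generate the brackets.
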